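\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qu}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\hC}{\widehat{C}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Sum}{\operatorname{Sum}}

\title{The homology of surface diffeomorphism groups and a conjecture of Haefliger and Thurston}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the discrete group of compactly supported diffeomorphisms of the disc has trivial second homology, and that two secondary classes identify its third homology with $\R^2$. This proves the Haefliger--Thurston conjecture in codimension two. It also shows that the second Mumford--Miller--Morita class is non-trivial for flat surface bundles.
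\end{abstract}
\maketitle

\section{Introduction}
The subject of this article is the low-dimensional homology of groups of $C^\infty$-diffeomorphisms of surfaces, taken with the discrete topology. Coefficients are integral unless indicated. Integration of the secondary classes $u_1c_2$ and $u_1c_1^2$ over the fibres of flat bundles gives a homomorphism
\[H_3(Diff^{\delta}_+(\Sigma_g)) \to \R^2,\]
and Morita asked whether it is always onto (\cite{Mor}, Problem 12.1). Bowden \cite{Bow} deduced this from a result of Rasmussen \cite{Ras}. His main theorem is that the map
\begin{equation}\label{incl}
H_k(Diff^{\delta}_c(D^2)) \to H_k(Diff^{\delta}_+(S^2))
\end{equation}
induced by the inclusion of a disc is rationally bijective for $k\le 2$ and rationally surjective for $k=3$. Here $Diff_c$ denotes the orientation preserving diffeomorphisms with compact support in the interior. That theorem compares two groups without computing either, and it leaves the following open.
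\begin{qu}
What are the groups in \eqref{incl} for $k=2,3$, and up to which degree is the map an isomorphism?
\end{qu}
\noindent We answer both parts.
\begin{thm}\label{main}
The group $H_2(Diff^{\delta}_c(D^2))$ is trivial, and $u_1c_2$ and $u_1c_1^2$ induce an isomorphism
\[H_3(Diff^{\delta}_c(D^2)) \cong \R^2.\]
The map \eqref{incl} is an isomorphism for $0\le k\le 3$. For $k=4$ it is not surjective, even rationally.
\end{thm}
Let $BS\Gamma_n$ and $B\overline{\Gamma}_n$ be the classifying spaces of oriented and of framed smooth Haefliger structures of codimension $n$. Haefliger and Thurston conjectured that $B\overline{\Gamma}_n$ is $2n$-connected, and Thurston proved that it is $(n+1)$-connected \cite{Thu}. Theorem \ref{main} settles the first case beyond his range.
\begin{cor}\label{HT}
The space $B\overline{\Gamma}_2$ is $4$-connected and $\pi_5(B\overline{\Gamma}_2)\cong\R^2$. The cube of the Euler class is non-zero in $H^6(BS\Gamma_2,\Q)$.
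\end{cor}
Kotschick and Morita asked whether the second Mumford--Miller--Morita class $e_2$ survives rationally on flat surface bundles (\cite{KM}, Problem 4). The classes $e_i$ with $i\ge3$ do not, by Bott vanishing.
\begin{cor}\label{surfaces}
Let $\Sigma$ be a compact connected oriented surface. The map
\[H_k(Diff^{\delta}_c(\Sigma))\to H_k(BDiff_c(\Sigma))\]
is bijective for $k\le2$ and surjective for $k=3,4$. For $k=3$ the classes $u_1c_2$ and $u_1c_1^2$ map its kernel isomorphically to $\R^2$. In particular, $e_2\neq0$ in $H^4(Diff^{\delta}_+(\Sigma_g),\Q)$ whenever $e_2$ is rationally non-zero on the mapping class group, for instance if $g\ge7$.
\end{cor}
The closest earlier results are due to Nariman. He extended Bowden's rational surjectivity to closed surfaces of genus at least $6$, and showed that the questions about $e_2$ and about the cube of the Euler class are equivalent \cite{Nar1}. He proved the piecewise linear conjecture in codimension two \cite{Nar2}, and recently the non-vanishing of $e_2$ in \emph{continuous} cohomology, leaving the discrete case open \cite{Nar3}. In low differentiability there are vanishing theorems of Tsuboi (\cite{Tsu1}, \cite{Tsu2}). The preprint \cite{Mei} addresses degrees below $2n$, which for $n=2$ is Thurston's range.

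We prove Theorem \ref{main} by showing that group homology injects into Gelfand--Fuks homology in degrees $2$ and $3$. By Section \ref{approx}, a cycle that bounds in the Lie algebra also bounds in the group, up to errors that decrease very quickly. This yields an infinite null-homology, which Section \ref{infinite} turns into a finite one by placing its terms side by side in the plane. The first step is a form of van Est's theorem and rests on that of Nomizu \cite{Nom}. Its use of multiplication by $2$ is borrowed from the treatment of Breen--Deligne resolutions by Clausen and Scholze \cite{Sch}. Infinite juxtaposition goes back to Mather \cite{Mat1} and was developed by Tsuboi, and our iterations are of Nash--Moser type. The overall scheme resembles the calculation of the $K$-theory of operator ideals in \cite{CT}.

\section{Results on small diffeomorphisms}
Put $G=Diff_c(\R^2)$, with product $gh=h\circ g$, and write ${}^gh=ghg^{-1}$ and $[g,h]={}^gh\,h^{-1}$. For a discrete group $H$ we let $C_*(H)$ be the normalised bar complex in positive degrees. Diffeomorphisms act on chains by conjugation. The \emph{length} of a chain is its number of simplices, counted with multiplicity. Normalised and unnormalised chains are homotopy equivalent by universal finite formulae, so we may use either in the variants below.

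We denote $C^s$-norms by $|\cdot|_s$ and call $|\cdot|=|\cdot|_0$ the \emph{size}. For a diffeomorphism $g$ these are the norms of $g-\id$, and for a simplex or a finite chain we take the maximum over all entries. A subset of $G$ is \emph{bounded} if its supports lie in one compact set and $|g^{\pm1}|_s$ is bounded for each $s$. We shall often use the standard estimates
\begin{equation}\label{est}
|X|_r\le C_s|X|^{1-r/s}|X|_s^{r/s},\qquad |g_1^{\pm1}\cdots g_n^{\pm1}|_s\le C_s\sum_i|g_i|_s .
\end{equation}
The second holds, with $C_s$ independent of $n$, when $\sum|g_i|_1$ is small. It follows by iterating $|gh|_s\le(1+C_s|h|_1)|g|_s+(1+C_s|g|_1)|h|_s$.

For a surface $M$ and $k\ge 1$ let $\Lambda_k(M)$ be the union, over compact $K\subset M$, of the completed $k$-th exterior powers of the Lie algebra of vector fields supported in $K$. Its elements are smooth kernels on $M^k$. These spaces form the Chevalley--Eilenberg complex, and we put $\Lambda_*=\Lambda_*(\R^2)$.
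\begin{lem}\label{Lie}
We have $H_1(\Lambda_*)=H_2(\Lambda_*)=0$, and the fibre integrals of $u_1c_2$ and $u_1c_1^2$ give $H_3(\Lambda_*)\cong\R^2$. Every bounded set of $2$-cycles is the boundary of a bounded set.
\end{lem}
\begin{proof}
The continuous cohomology of the vector fields on $T^2$ is finite dimensional in each degree, vanishes in degrees $1$ and $2$, and has the two fibre integrals as a basis in degree $3$ (\cite{BS}, \cite{Hae}). By the closed range theorem, the homology of the Fr\'echet complex $\Lambda_*(T^2)$ is dual to it.

Suppose $H_k(\Lambda_*(M))=0$. By Baire's theorem and the open mapping theorem, the $k$-cycles supported in a given compact set all bound within one larger compact set. Surjections of nuclear Fr\'echet spaces lift bounded sets, so the last assertion will follow from the first. Completed tensor products of such spaces are exact. Hence, if $\Lambda_*(M)$ is acyclic below degree $r$, the homology of $\Lambda_*(M\sqcup M')$ in degrees $\le r$ is the sum of those of $\Lambda_*(M)$ and $\Lambda_*(M')$.

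Now let $Y$ be $\R$ or $S^1$, and assume that $\Lambda_*(\R\times Y)$ is acyclic below degree $r$. Take $r+2$ points $p_i\in S^1$ and put $U_i=(S^1\setminus p_i)\times Y$. The sets $U_i^k$ cover $(S^1\times Y)^k$ for $k\le r+1$, so partitions of unity show that the \v{C}ech spectral sequence computes the homology of $\Lambda_*(S^1\times Y)$ up to degree $r$. Intersections of the $U_i$ are disjoint unions of copies of $\R\times Y$. Inclusions between these copies induce the identity on homology, by Cartan's homotopy formula. Thus $\Lambda_*(\R\times Y)\to\Lambda_*(S^1\times Y)$ is an isomorphism on homology up to degree $r$. We apply this twice, to pass from $\R^2$ to $T^2$, for $r=1,2,3$ in turn.
\end{proof}

Left translations of $G$ are affine maps. For $g_i=\id+X_i$ close to the identity we put
\[I[g_1|\cdots|g_k]=\frac1{k!}\int\omega\wedge\dots\wedge\omega\ \in\Lambda_k,\]
where $\omega$ is the Maurer--Cartan form and we integrate over the affine simplex with vertices $1,g_1,\dots,g_1\cdots g_k$. With the appropriate sign for the differential of $\Lambda_*$, Stokes' theorem makes $I$ a chain map. Moreover $|I\sigma|_s\le C_s|\sigma|_s$, and
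\begin{equation}\label{lead}
\bigl|I\sigma-\tfrac1{k!}X_1\wedge\dots\wedge X_k\bigr|\le C|\sigma|_1^{k+1}\qquad\text{for }\sigma=[g_1|\cdots|g_k].
\end{equation}

We also need a Fourier truncation on a closed square $K$. For an integer $\nu\ge1$, take a standard cut-off function on each side which vanishes within $1/(2\nu)$ of the ends and is $1$ at distance at least $1/\nu$ from them. Let $E_\alpha$ run through the $O(\nu^2)$ fields $f(x)e(y)\partial_x$ and $f(x)e(y)\partial_y$, where $f$ and $e$ are the cut-off sines and cosines of frequency at most $\nu$. For $\xi\in\Lambda_k$ supported in $K$, let $S_\nu\xi$ be the combination of the $E_{\alpha_1}\wedge\dots\wedge E_{\alpha_k}$ formed with the Fourier coefficients of $\xi$. As $\xi$ is flat along the boundary,
\begin{equation}\label{trunc}
|E_\alpha|_s\le C_s\nu^s,\qquad |\xi-S_\nu\xi|\le C_s\nu^{2k-s}|\xi|_s\quad(s>2k).
\end{equation}

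Let $J$ be a countable set with weights $w_a\ge1$, equal to $1$ unless specified. Numbers $t_a\ge0$ are \emph{rapid} if $\sum_a w_at_a^\theta<\infty$ for every $\theta>0$. A diagonal argument then gives $\theta_a\to0$ such that $t_a^{\theta_a}$ is still rapid. Hence there are powers $m_a$ of $4$ such that $1/m_a$ is rapid and $m_a\le C_\theta t_a^{-\theta}$ for all $\theta>0$. We call these \emph{slow} for $(t_a)$.

A family in $G$ is \emph{rapid} if it is bounded and its sizes are rapid. By \eqref{est} all its $C^s$-norms are then rapid. Such families form a group $\cK(J)$. We let $B_*(J)$ be the complex of rapid families of chains of uniformly bounded length.
\begin{lem}\label{perfect}
The group $\cK(J)$ is perfect, and $C_*(\cK(J))\to B_*(J)$ is an isomorphism on homology up to degree $3$.
\end{lem}
\begin{proof}
We use smooth perfectness (\cite{HRT}, Prop.\ 4). Any $g$ near the identity and supported in a given compact set is a product of a fixed number of commutators $[u_i(g),\exp X_i]$. Here the $X_i$ are fixed, the maps $u_i$ are smooth with $u_i(1)=1$, and all supports lie in a larger compact set. Near the identity, smooth maps preserve rapid families. Since $G$ is perfect \cite{Thu}, finitely many indices do not matter. It thus suffices to show that each $u\in\cK(J)$ is congruent to ${}^{\exp X}u$ modulo commutators in $\cK(J)$.

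Let $m=(m_a)$ be slow for $(|u_a|)$. Working index by index, put $T=\exp(X/m)$ and $v=u\cdot{}^Tu\cdots{}^{T^{m-1}}u$. Both families are rapid, by \eqref{est}, and ${}^Tv=u^{-1}\,v\cdot{}^{\exp X}u$, as required.

A family of chains of bounded length has finitely many combinatorial types. So $B_*(J)$ is the direct limit of $\bigoplus_iC_*(\cK(J_i))$ over finite partitions $J=\bigsqcup J_i$. The second assertion now follows from the K\"unneth formula for a product of perfect groups.
\end{proof}

\section{Results on approximate cycles}\label{approx}
In this section everything depends on an integer $j\ge0$, and a quantity bounded by $2^{C(j+1)}$ is called \emph{moderate}. Index sets have the form $J=\bigsqcup J_j$ with $\#J_j$ moderate. A family of diffeomorphisms, vector fields or elements of $\Lambda_k$, supported in one compact set, is \emph{small} if for some $\theta>0$
\[|g_a|_s\le C_s2^{-\theta j}\qquad\text{for all $s$, $j$ and }a\in J_j.\]
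It is \emph{negligible} if this holds for every $\theta$. Small families in $G$ form a group $\cG(J)$ and negligible ones form a normal subgroup $\cN(J)$. The latter is $\cK(J)$ for the weights $2^j$, so it is perfect.

Let $\cC_*$ be the complex of sequences of chains $c_j=\sum_{a\in J_j}\pm\sigma_a$ with $(\sigma_a)$ small. The subcomplex $\cT_*$ of \emph{thin} chains is generated by the sequences $\sum_{a\in J_j}(\sigma_a-\sigma'_a)$ in which the entries of $\sigma$ and $\sigma'$ differ negligibly; degenerate simplices are allowed here. Put $\overline{\cC}_*=\cC_*/\cT_*$. Let $\overline{\Lambda}_*$ consist of the sequences in $\Lambda_*$ that are moderate multiples of bounded ones, modulo negligible sequences.
\begin{prop}\label{vanEst}
The map $I:\overline{\cC}_*\to\overline{\Lambda}_*$ is a quasi-isomorphism.
\end{prop}
Two simple devices are used. First, suppose that a formula depends on an integer $R$, has $C_R$ terms and has error $C_{R,s}2^{-R\theta j}$. If $R=R(j)\to\infty$ slowly enough, it has a moderate number of terms and negligible error. Secondly, if we join those members of a moderate set of small simplices that lie within a given negligible distance, the resulting \emph{clusters} have negligible diameter. Thus an unnormalised chain is thin exactly when its coefficients sum to zero on each cluster, for some such distance.

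We begin with the abelian case. Define $\overline{\cC}{}^{ab}_*$ in the same way from the additive group of vector fields.
\begin{lem}\label{abelian}
The map $[X_1|\cdots|X_k]\mapsto\frac1{k!}X_1\wedge\dots\wedge X_k$ induces $H_k(\overline{\cC}{}^{ab}_*)\cong\overline{\Lambda}_k$.
\end{lem}
\begin{proof}
By \eqref{trunc}, for any given chain on either side there are $\nu_j=2^{o(j)}$ such that $S_{\nu_j}$ changes it negligibly. So we may replace the vector fields by $\R^{d}$, where $d=d_j=2^{o(j)}$.

\emph{Real coefficients.} Let $\overline{\cC}{}^{\R}_*$ be defined with moderately many terms and moderate real coefficients, modulo thin chains with such coefficients and chains with negligible coefficients. Clustering shows that $\overline{\cC}{}^{ab}_*$ is a subcomplex. The quotient $Q_*$ has coefficients in $\R/\Z$, and we claim that it is acyclic.

Let $T$ halve all entries and put $p(T)=\prod_{q=1}^k(1-2^qT)$. For a rational vector space, the map in the statement is a natural quasi-isomorphism from the bar complex to the exterior algebra, and it annihilates $p(T)$ in degrees $\le k$. The bar complex consists of projective functors. Hence $p(T)$ is null-homotopic in these degrees by a universal finite formula, which applies to $Q_*$. On the other hand, write $1/p(T)=\sum n_iT^i$ with $n_i\in\Z$, and put $U=\sum_{i\le j^2}n_iT^i$. This operator is well defined on $Q_*$. Indeed, if $\epsilon>0$ is a negligible coefficient, then either $|n_i|\epsilon\le\sqrt\epsilon$, or $2^{-i}$ is negligible and $T^i$ has thin image. Since $T^i$ has thin image for $i>j^2$, the operator $U$ is inverse to $p(T)$. This proves the claim.

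\emph{The case $d=1$.} We now use real coefficients and write simplices as $(x_0,\dots,x_k)$ modulo translation. Let $\lfloor\cdot\rfloor_l$ denote rounding down to $2^{-l}\Z$, and consider the chain maps
\[\rho_l(x_0,\dots,x_k)=\int_0^1(\lfloor x_0+t\rfloor_l,\dots,\lfloor x_k+t\rfloor_l)\,dt .\]
Averaging the prism between the roundings at levels $l$ and $l+1$ gives a homotopy from $\rho_l$ to $\rho_{l+1}$. Modulo translation the integrands take boundedly many values, so these are finite sums. If the $x_i$ move by a negligible amount $\epsilon$, the coefficients change by $O(2^l\epsilon)$. This is negligible unless $2^{-l}\le\sqrt\epsilon$, and in that case each simplex of the prism is negligibly close to a degenerate one. The sum of these homotopies over $j\le l<j^2$ is therefore well defined on $\overline{\cC}{}^\R_*$. It joins $\rho_j$ to $\rho_{j^2}$, which is the identity there.

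Finally, the bar complex of $2^{-j}\Z$ contracts onto the multiples of $[2^{-j}]$ by the usual inductive coning. This stays in the convex hull of each simplex and uses moderately many terms.

\emph{General $d$.} Restore degree $0$, apply the Eilenberg--Zilber equivalence one coordinate at a time, and then apply the contraction above in each factor. In degree $k$ at most $k$ factors have positive degree, so the number of terms is polynomial in $d$ and $2^j$. All these operators respect thin chains. Hence every cycle is homologous to a moderate real combination of the coordinate tori with sides $2^{-j}$. These map to $2^{-jk}$ times the standard basis of $\bigwedge^k\R^d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vanEst}]
Let $\mathfrak f_r^R$ be the free nilpotent rational Lie algebra of class $R$ on $r$ generators. Let $\mathbf A$ be the preadditive category with objects $[r]$, $r\ge0$, and morphisms
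\[\mathbf A([r],[k])=\varprojlim_R\Z[(\mathfrak f_r^R)^k],\]
composed by substitution. Let $\cP([r])$ be the group of sequences of moderate formal sums of $r$-tuples of small vector fields, modulo sums of differences of negligibly close tuples. A morphism $(\varphi_R)$ acts on a given sequence by substitution into $\varphi_{R(j)}$, for any sufficiently slow $R(j)\to\infty$. Lie polynomials that agree up to order $R$ have values differing by $O(2^{-R\theta j})$. So the result is independent of the choices and compatible with composition, and $\cP$ is an additive functor on $\mathbf A$.

Consider the complexes of contravariant functors
\[\mathbf C([r])=\varprojlim C_*(\exp\mathfrak f_r^R),\quad \mathbf C^{ab}([r])=\varprojlim C_*(\mathfrak f_r^R,+),\quad \mathbf L_q([r])=\varprojlim{\textstyle\bigwedge^q_\Q}\mathfrak f_r^R\ \ (q\ge1).\]
The terms of the first two are summands of representable functors, hence projective. Clearly $\cP\otimes_{\mathbf A}\mathbf C^{ab}=\overline{\cC}{}^{ab}_*$. By Taylor's formula and successive approximation, $\exp$ is a bijection from small vector fields modulo negligible ones to $\cG(J)/\cN(J)$, and it carries the Campbell--Hausdorff series to the product. Hence also $\cP\otimes_{\mathbf A}\mathbf C=\overline{\cC}_*$.

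Antisymmetrisation is a quasi-isomorphism $\mathbf C^{ab}\to(\mathbf L,0)$, since this holds for each $R$ and the towers are surjective. Therefore
\[H_k(\overline{\cC}{}^{ab}_*)=\bigoplus_{p+q=k}\operatorname{Tor}^{\mathbf A}_p(\cP,\mathbf L_q).\]
The map of Lemma \ref{abelian} is the projection to $p=0$ followed by evaluation of Lie series. We conclude that the higher Tor groups vanish and that $\cP\otimes_{\mathbf A}\mathbf L_q=\overline{\Lambda}_q$.

Next put $\gamma_t(g)=\exp(t\log g)$ and integrate $\omega^{\wedge k}/k!$ over the cubes
\[(t_1,\dots,t_k)\mapsto\gamma_{t_1}\bigl(g_1\gamma_{t_2}(g_2\cdots\gamma_{t_k}(g_k))\bigr).\]
For a finite dimensional nilpotent rational Lie algebra $\mathfrak n$, this gives a natural chain map from $C_*(\exp\mathfrak n)$ to the Chevalley--Eilenberg complex. It is a quasi-isomorphism by Nomizu's theorem \cite{Nom}, because the integral homology of $\exp\mathfrak n$ in positive degrees is the rational homology of any lattice. We obtain a quasi-isomorphism $\mathbf C\to(\mathbf L,\partial)$. By the vanishing of Tor it induces a quasi-isomorphism $\overline{\cC}_*\to\overline{\Lambda}_*$.

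The same cubes with $\gamma_t(g)=(1-t)\id+tg$ give $I$. Linear interpolation between the two choices of $\gamma$ gives a chain homotopy on unnormalised chains.
\end{proof}

We shall need to separate the negligible part of a thin chain from the rest. Let $\cE_{p,q}$, for $p\ge0$ and $q\ge1$, consist of the sequences $\sum_{a\in J_j}\pm\tau_a\otimes\sigma_a$, where $\tau$ is a small $p$-simplex and $\sigma$ a negligible $q$-simplex. We give it the differentials of the double complex $C_p(H,C_q(N))$ of a group $H$ acting on a normal subgroup $N$. By the twisted Eilenberg--Zilber theorem, the total complex of the latter is equivalent to $C_*(N\rtimes H)/C_*(H)$ through universal finite formulae. The difference of the two projections $N\rtimes H=H\times_{H/N}H\to H$ then gives a chain map $\pi:\cE_*\to\cT_*$, which is the inclusion for $p=0$.
\begin{lem}\label{thin}
The map $\pi$ is an isomorphism on homology up to degree $3$. The same holds at each fixed $j$, where $N=H=G$.
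\end{lem}
\begin{proof}
The cone of $\pi$, shifted by one, is equivalent to the total complex $\mathcal Z$ obtained by taking moderate sums in
\begin{equation}\label{square}
C_*(H\times_{H/N}H)\to C_*(H)\oplus C_*(H)\to C_*(H/N),
\end{equation}
for $H=\cG(J)$ and $N=\cN(J)$. For any one pair $(H,N)$, the total complex of \eqref{square} computes the relative homology of a map to $B(H/N)$ whose fibre is the join $BN*BN$. If $N$ is perfect, the reduced homology of the join starts in degree $5$, so this total complex is acyclic up to degree $5$. This proves the second assertion.

Take an unnormalised cycle of $\mathcal Z$ of degree $n\le5$. Cluster its iterated faces, including images under the maps in \eqref{square}, from the top degree down. Choose the distances so that the boundary cancels within clusters and the faces of a cluster lie in clusters. Picking representatives gives families of cells $\sigma^{(i)}$, indexed by moderate sets $J^{(i)}$, with face maps $J^{(i)}\to J^{(i-1)}$ that are correct in the groups of families.

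By the acyclicity for $J=J^{(i)}$ we can solve $\partial\mathsf h\sigma^{(i)}=\sigma^{(i)}-\mathsf h\partial\sigma^{(i)}$ inductively, pulling back the earlier solutions along the face maps. The signed sum of $\mathsf h\sigma^{(n)}$ over the terms of our cycle has that cycle as boundary.
\end{proof}

\section{Results on infinite chains}\label{infinite}
We return to weighted countable sets $J$. Let $\hC_*(J)$ consist of the families of formal sums $v_a=\sum_\sigma n_{a,\sigma}\sigma$ with integer coefficients, whose entries lie in one bounded set and which satisfy
\[\sum_{a,\sigma}w_a|n_{a,\sigma}|\,|\sigma|^\theta<\infty\qquad\text{for all }\theta>0.\]
Only finitely many terms exceed any given size, so the boundary is well defined. We write $\hC_*$ if $J$ is a point. Our aim is the following.
\begin{prop}\label{summation}
Let $k=2$, or let $k=3$ and assume $H_2(G)=0$. Suppose that a finite $k$-cycle $z$ satisfies
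\[z=\partial u+\sum_a(g_a-1)v_a\]
with $u\in\hC_{k+1}$, a bounded family $(g_a)$ and a cycle $(v_a)\in\hC_k(J)$. Then $[z]=0$ in $H_k(G)$.
\end{prop}
The first two lemmas are proved by one iteration scheme.
\begin{lem}\label{fill}
We have $H_1(\hC_*(J))=0$. If $H_2(G)=0$, then also $H_2(\hC_*(J))=0$.
\end{lem}
\begin{proof}
Weight each $1$-simplex occurring in a given chain, or as a face of it, by its total multiplicity. Lemma \ref{perfect} gives a rapid family of $2$-chains $\mathsf h\tau$ of bounded length with $\partial\mathsf h\tau=\tau$. This proves the first assertion. It also writes any $2$-cycle as the sum of the cycles $\sigma-\mathsf h\partial\sigma$. So it is enough to fill a rapid family of $2$-cycles of bounded length.

\emph{Words and moves.} A \emph{symbol} is a pair of \emph{letters} $(a,b)$ in $G$, with value $[a,b]$. A \emph{word} $W$ is a sequence of symbols $(a_i,b_i)$. Let $p_i$ be the product of its first $i$ values. Fix a $2$-chain $c(a,b)$ in the free group whose boundary is the $1$-simplex given by $[a,b]$, and put
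\[c(W)=\sum_i\bigl(c(a_i,b_i)-[\,p_{i-1}\,|\,[a_i,b_i]\,]\bigr).\]
We only consider words with total value $1$, so this is a cycle. By Lemma \ref{perfect} and Hopf's formula, we may assume that our cycles have this form, with words of fixed length. Discarding finitely many, which bound by hypothesis, we have $I(c(W))=\partial\eta$ for a rapid family of chains $\eta$, by Lemma \ref{Lie}. Fix a square $K$ containing all supports.

A \emph{move} replaces a subword by another of the same value, using one of finitely many identities in a free group. As free groups have trivial $H_2$, it changes $c(W)$ by the boundary of a universal $3$-chain $x$. The entries of $x$ are words in the generators of the identity and the preceding product $p_i$. We then replace $\eta$ by $\eta+I(x)$.

\emph{One step.} Let $W$ have length at most $N$ and letters of size at most $\delta$, and let $|\eta|\le\delta^2$. Let $\mu_s\ge1$ bound the $C^s$-norms of $\eta$ and the letters. Assume that
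\begin{equation}\label{hyp}
N\le\delta^{-\varepsilon},\qquad\mu_S\le\delta^{-100},
\end{equation}
where $\varepsilon$ is small, $S$ is large and $\delta$ is small, chosen in that order. We claim that moves lead to data of the same kind with
\begin{equation}\label{step}
\delta'=\delta^{6/5},\qquad\mu'_s=C_s\delta^{-15}\mu_s,\qquad N'=N(\nu\log\delta^{-1})^C,
\end{equation}
where $\nu^s\le C_s\delta^{-12}\mu_s$ for all $s$. The moves will use at most $N'$ simplices, of size at most $\delta^{1/2}$ and $C^s$-norm at most $\mu'_s$.

Write $\lesssim$ for an inequality up to a factor $\delta^{-\varepsilon'}$, where $\varepsilon'$ is as small as we please for suitable $\varepsilon$ and $S$. Whenever we truncate, we take the least $\nu$ making all the errors in \eqref{trunc} at most $\delta^5$. For chains of degree at most $3$ with norms $\mu_s$, minimality gives $\nu^{s-6}\le C_s\delta^{-5}\mu_s$. Hence $\nu\lesssim1$ and $\nu^s\le C_s\delta^{-6}\mu_s$. We shall truncate twice, and apart from products of $\lesssim1$ factors we form only one layer of products, of $\lesssim\delta^{-2/3}$ factors. So \eqref{est} gives the bound $\mu'_s$ for each element $g$ as it is constructed, and with it $|g|_3\lesssim|g|+\delta^5$.

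All letters will have size $\lesssim\delta^{2/3}$ and all symbols will satisfy $|a||b|\lesssim\delta^2$. We call a symbol an \emph{error} if $|a||b|\lesssim\delta^{8/3}$. Write $\langle X,Y\rangle=(\id+X,\id+Y)$, and let $\xi(W)$ be the sum of $X\wedge Y$ over the symbols of $W$. By \eqref{lead}, $\xi(W)=\pm\partial\eta$ up to $\lesssim\delta^3$, with a universal sign.

(a) \emph{Removing $\eta$.} Truncation writes $\eta$, up to $\delta^5$, as a sum of $O(\nu^6)$ terms $X\wedge Y\wedge Z$ with factors of size $\lesssim\delta^{2/3}$. For each term put $a=\id+X$, $b=\id+Y$, $c=\id\pm Z$ and append the Hall--Witt word
\[([a,b],{}^bc)\ ([b,c],{}^ca)\ ([c,a],{}^ab),\]
whose value is $1$. Up to $\lesssim\delta^{8/3}$, this changes $\xi(W)$ by $\pm\partial(X\wedge Y\wedge Z)$. By \eqref{lead} it changes $\eta$ by a universal multiple of $X\wedge Y\wedge Z$, to the same accuracy. Comparing the trilinear terms in $\partial I=I\partial$ shows that this multiple is $\pm1$ and that the relation $\xi(W)=\pm\partial\eta$ persists. With the right sign in $c$, we reach $|\eta|,|\xi(W)|\lesssim\delta^{8/3}$.

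In every later move, the sizes of any three distinct generators have product $\lesssim\delta^{8/3}$. So the bound on $\eta$ is preserved, again by \eqref{lead}.

(b) \emph{Collecting terms.} An error can be moved to the left past another symbol by conjugating its letters. Two symbols can be interchanged at the cost of an error, namely the pair of their values. The identity
\[[aa',b]=[a,[a',b]]\,[a',b]\,[a,b],\]
applied twice, shows that $\langle X+X',Y\rangle$ and $\langle X,Y\rangle\langle X',Y\rangle$ are interchangeable up to errors. The words $\langle X,X\rangle$, $\langle0,Y\rangle$ and $\langle X,Y\rangle\langle Y,X\rangle$ may be inserted or deleted. Thus symbols are alternating and biadditive modulo errors.

Truncate the letters with a common $\nu$, and expand their coefficients in binary digits down to $\delta^5$. Let $\delta_*\in[\delta,2\delta)$ be a power of $2$. By shifting factors of $2$ between the two letters, one at a time, we turn each symbol into errors and symbols $\langle\delta_*E_\alpha,tE_\beta\rangle$ with $\alpha<\beta$. Treat the symbols of $W$ from left to right, keeping the errors on the left and a single symbol for each pair $\alpha<\beta$. Each symbol of $W$ costs $(\nu\log\delta^{-1})^C$ moves. At the end, $\delta_*t$ is the corresponding Fourier coefficient of $\xi(W)$, as it stood after (a), up to $\lesssim\delta^5$. So the whole word consists of errors.

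(c) \emph{Balancing.} Consider an error $(a,b)$ with $|a|>\delta^{4/3}$; the case $|b|>\delta^{4/3}$ is symmetric. Let $m$ be a power of $2$ comparable to $|a|\delta^{-4/3}$ and put $u=\id+(a-\id)/m$. Then $a=u^ma'$ with $|a'|\lesssim\delta^{4/3}$, and $[a,b]={}^{u^m}[a',b]\,[u^m,b]$. To the last symbol we apply
\[[v^2,b]=[v,{}^vb\,b]\,[{}^vb,[b,v]]\]
a total of $\log_2m$ times. The second letter becomes a product of $m$ conjugates of $b$ by powers of $u$. All letters now have size $\lesssim\delta^{4/3}$, and the claim follows.

\emph{Iteration.} The estimates \eqref{step} preserve \eqref{hyp}. For fixed $s$ the quantity $\mu_s\delta^{100}$ decreases once $C_s\delta^5\le1$, which happens after a bounded number of steps. Hence $\mu_s\le C'_s\delta^{-100}$ throughout, uniformly in the family. It follows that $\nu=\delta^{-o(1)}$, and then that $N=\delta^{-o(1)}$. By interpolation, all simplices used lie in a bounded set.

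Starting from $\delta=\delta_0$, the sum of the $3$-chains of all the moves is thus an infinite chain with boundary $-c(W)$, and it satisfies $\sum|\sigma|^\theta\le C_\theta\delta_0^{\theta/4}$. The starting values $\delta_0$ can be chosen rapid, and \eqref{hyp} holds for all but finitely many members of the family. The others bound by hypothesis.
\end{proof}

Call a diffeomorphism \emph{elementary} if it sends $(x,y)$ to one of
\[(x+b(x),y),\quad(x,y+b(x)),\quad(x,y+b(y)),\quad(x+b(y),y),\]
where $b$ has compact support. A family of these is rapid if the functions $b$ are.
\begin{lem}\label{elementary}
Let $(g_a)$ be bounded and let $(v_a)\in\hC_k(J)$ be a cycle. Then $\sum(g_a-1)v_a$ is homologous in $\hC_*$ to $\sum(\phi_e-1)v'_e$, for a rapid family $(\phi_e)_{e\in J'}$ of elementary maps and a cycle $(v'_e)\in\hC_k(J')$.
\end{lem}
\begin{proof}
Take a square $K$ containing all supports in its interior. Bounded sets are precompact and $Diff_c(K)$ is connected \cite{Sma}. So each $g_a$ is a product of boundedly many elements from a bounded set as close to the identity as we like. As $(gh-1)v=(g-1)hv+(h-1)v$, we may assume that all $g_a$ are that close. We now suppress the index $a$.

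\emph{Approximating $g$.} Let $g=\id+X$ have size at most $\delta$ and norms $\mu_s$ as in \eqref{hyp}. We have
\[3X=[\partial_x,xX]+[\partial_y,yX]-[x\partial_x+y\partial_y,X].\]
Truncation and binary expansion, as in the previous proof, write $X$ up to $\lesssim\delta^5$ as a sum of $O(\nu^2\log\delta^{-1})$ terms $\pm2^{-l}[A,E_\alpha]$. Here $\delta^5\le2^{-l}\le C\delta$, and $A$ is one of the three affine fields above.

Put $t=2^{-l/4}$ and suppose, say, that $E_\alpha=f(x)e(y)\partial_y$. Let $F$ be a primitive of $e$, and let $h$ be the commutator of the maps $(x,y\pm tf(x))$ and $(x,y+tF(y))$. Then $h=\id\pm t^2E_\alpha$ up to $\lesssim t^3$. Let $h'$ be $\id+t^2A$, cut off outside a fixed neighbourhood of $K$. As $t\ll1/\nu$, both $h$ and $[h',h]$ are supported in $K$, and $[h',h]=\id\pm2^{-l}[A,E_\alpha]$ up to $\lesssim t^5$. Hence $g=g'q$, where $q$ is the product of these commutators and $g'$ obeys the first two bounds of \eqref{step}.

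Iterating as before gives $g=g_0$ and $g_i=g_{i+1}q_i$, with $|g_i|\le\delta_i=\delta_0^{(6/5)^i}$. Each $q_i$ is a product of $\delta_i^{-o(1)}$ commutators, and all these elements lie in a bounded set. On any fixed compact set, $h$ agrees with a product of four elementary maps, and near $K$ the map $h'$ agrees with a product of two. These depend only on $\nu,\alpha,l,A$ and a sign. So at level $i$ only $\delta_i^{-o(1)}$ different ones occur, for all indices $a$ together. They form a rapid family.

\emph{Telescoping.} Let $P_g$ be the usual prism operator, with $\partial P_g+P_g\partial=g-1$. For $u\in\hC_k$ with finite boundary, define the cycle
\[\kappa(g,u)=(g-1)u-P_g\partial u.\]
Then
\begin{gather*}
\kappa(g,u)=\partial P_gu\quad\text{if $u$ is finite},\qquad\kappa(gh,u)\sim\kappa(g,hu)+\kappa(h,u),\\
\kappa(g,hu)-\kappa(g,u)=(g-1)\kappa(h,u)+\partial P_gP_h\partial u,
\end{gather*}
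where $\sim$ holds up to the boundary of a universal finite expression in $g$, $h$ and $\partial u$. Applied to $h'h=[h',h]hh'$, these rules give
\begin{equation}\label{comm}
\kappa([h',h],hh'u)\sim(h'-1)\kappa(h,u)-(h-1)\kappa(h',u).
\end{equation}
If $u$ is supported in $K$, then so is $\kappa(h,u)$. Hence $h$ and $h'$ act on the right-hand side through products of elementary maps.

Let $u_i$ be the part of $v$ made of simplices of size at most $\delta_i$, conjugated by $q_{i-1}\cdots q_0$. The chains $\partial u_i$ and $q_iu_i-u_{i+1}$ have size $O(\delta_i)$, and their total length over all $a$ is $\delta_i^{-o(1)}$. We have $(g-1)v\sim\kappa(g_0,u_0)$, with equality for all but finitely many $a$, and
\[\kappa(g_i,u_i)\sim\kappa(g_{i+1},u_{i+1})+\kappa(q_i,u_i).\]
Expand the last term into commutators, apply \eqref{comm}, and sum over $i$ and $a$. Each simplex $\sigma$ of $v$ contributes $|\sigma|^{-o(1)}$ conjugates by elements of a bounded set. Level $i$ contributes $\delta_i^{-o(1)}$ further simplices, of size at most $\delta_i^{1/3}$. So all sums lie in $\hC_*$, and the terms $\kappa(g_i,u_i)$ with $i\ge1$ cancel. Grouping what remains by elementary maps proves the lemma.
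\end{proof}

We now describe the juxtaposition. For a weighted set $J_0$, give $J_0\times\Z^2$ the weights $w_a(1+|n|)$. The group $\Z^2$ acts on $\cK(J_0\times\Z^2)$ by shifts. Let $J$ be a countable set over $J_0$, with the pulled back weights, and let $z\in B_k(J)$ be a cycle, $k\le3$. A \emph{placement} of $z$ is a map $p:J\to\Z^2$ such that one of its coordinates is injective on every fibre over $J_0$, and $z$ is rapid for the weights $w(1+|p|)$. Placements exist: discard zero terms and enumerate each fibre by decreasing size. By Lemma \ref{perfect}, a placement gives a class in the coinvariants
\[\{z\}\in H_k(\cK(J_0\times\Z^2))_{\Z^2}.\]
\begin{lem}\label{place}
The class $\{z\}$ does not depend on the placement. It is therefore additive in $z$ and under partitions of $J$, is unchanged by re-indexing over $J_0$, and vanishes on boundaries.
\end{lem}
\begin{proof}
Suppose that $p$ and $p'$ have the same injective second coordinate. Put a copy of $\pm z_a$ at each point of the half-open horizontal segment between $p(a)$ and $p'(a)$, the sign depending on its direction. The segments are disjoint, so we get a cycle $x\in B_k(J_0\times\Z^2)$. It satisfies $(T-1)x=p'_*z-p_*z$, where $T$ is the horizontal shift. The same works vertically. If $e$ is the enumeration above, any placement is joined to $(e,e)$ by two such changes.
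\end{proof}

Now let $J_0$ be a point. Take a sequence $(\phi_i)_{i\in\Z}$ of elementary maps of the first two kinds, rapid for the weights $1+|i|$. It acts on $\cK(\Z^2)$ by conjugating the $i$-th column by $\phi_i$. The other two kinds act in the same way on rows. Let $A_k$ be the coinvariants of $H_k(\cK(\Z^2))$ under these automorphisms and the shifts.
\begin{lem}\label{inject}
Placing $G$ at the origin induces an injection $H_k(G)\to A_k$.
\end{lem}
\begin{proof}
A relation in $A_k$ involves finitely many elements and automorphisms. Choose $\ell$ so that all their supports, and the graphs of all the functions $b$ over their supports, lie well inside the square of side $\ell$ about the origin. Send a family $(g_n)$ supported there to the diffeomorphism that is a copy of $g_n$ on the translate of the square by $\ell n$. It differs from the identity by a Schwartz function. After conjugation by $(\arctan,\arctan)$ it therefore extends by the identity to an element of $G$.

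The shifts are now induced by translations. The other automorphisms are induced by the maps $(x+b(x),y+b'(x))$ and their transposes, with $b$ and $b'$ Schwartz functions. In the new coordinate $t$, the field $\partial_y$ becomes $\cos^2t\,\partial_t$, which extends smoothly. So all these maps extend to elements of $G$, and they act trivially on $H_k(G)$. On the copy of $G$ at the origin our homomorphism is conjugation by an element of $G$.
\end{proof}

Let $V\subset\R^2$ be the $x$-axis or the origin, and let $\lambda_V$ be the map $(x,y/2)$ or $(x/2,y/2)$ respectively. It acts on chains so as to shrink supports. We call a rapid family \emph{$V$-sparse} if the maximal distances of its supports from $V$ are rapid too. This defines subcomplexes $B^V_*(J)$ and, counting simplices with multiplicity, $\hC^V_*(J)$. Finite chains are sparse.

Suppose that, for all $J$, the complex $B_*(J)$ is acyclic below degree $k\le 3$. Given a chain in $\hC_k(J_0)$, we can then choose rapid families $\mathsf h\tau$ of bounded length, on its faces $\tau$ of degree less than $k$, such that $\partial\mathsf h+\mathsf h\partial=1$. For a cycle $v=\sum\pm\sigma$ we put
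\[\Sum(v)=\bigl\{\bigl(\pm(\sigma-\mathsf h\partial\sigma)\bigr)_\sigma\bigr\}.\]
Two choices of $\mathsf h$ change $\sigma-\mathsf h\partial\sigma$ by $\mathsf f\partial\sigma$, where $\mathsf f$ takes values in cycles. Since $\partial v=0$, these terms cancel in pairs, so Lemma \ref{place} shows that $\Sum(v)$ is well defined. The same lemma shows that $\Sum$ is additive and vanishes on boundaries. It sends a cycle of $B_k(J_0)$ to its class placed at the origin. All this applies equally to $B^V_*$ and $\hC^V_*$. By Lemma \ref{perfect}, $\Sum$ is defined on $H_2(\hC_*(J_0))$. In degree $3$ we have to pass to sparse chains.
\begin{lem}\label{sparse}
Assume $H_2(G)=0$. Then $B^V_*(J)$ and $\hC^V_*(J)$ are acyclic in degrees $1$ and $2$, and
\[H_3(\hC^V_*(J))/(1-\lambda_V)\cong H_3(\hC_*(J))/(1-\lambda_V).\]
\end{lem}
\begin{proof}
Let $y\in B^V_i(J)$ be a cycle, and let $m_a$ be slow for its sizes and its distances from $V$. Stretch $y_a$ away from $V$ by the factor $m_a$. The result is sparse for the weights $w_am_a$. If it has a rapid filling for these weights, shrinking back gives a sparse filling of $y$. So it suffices to show that sparse cycles bound in $B_*(J)$, for all weights. For $i=1$ this is Lemma \ref{perfect}.

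For $i=2$, stretch $y_a$ vertically by $m_a=l_a^2$, and let $J_0$ be $J$ with the weights $w_am_a$. The stretched cycle bounds in $\hC_*(J_0)$ by Lemma \ref{fill}. Applying $\Sum$, we see that its class in $H_2(\cK(J_0\times\Z^2))_{\Z^2}$ vanishes. Let the square of side $\ell$ about the origin contain all supports occurring in this relation in its interior. For each $a$, shrink the entries vertically by $m_a$ and juxtapose them along the lattice with basis
\[\ell\,(l_a^{-1},l_a^{-2}),\qquad\ell\,(0,l_a^{-1}).\]
The translates of an $\ell\times\ell l_a^{-2}$ rectangle by this lattice have disjoint interiors. Conjugating as in Lemma \ref{inject}, we obtain a homomorphism to $\cK(J)$. As $1/l_a$ is rapid, the two shifts become \emph{inner} automorphisms of $\cK(J)$. Our cycle is sent to a conjugate of $y$ by a fixed element of $G$. Hence $y$ bounds. The contractions $\mathsf h$ now give the acyclicity of $\hC^V_*(J)$.

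Finally, $1-\lambda_V$ is bijective on $\hC_*(J)/\hC^V_*(J)$. It is onto because $\sigma-\lambda_V^n\sigma=(1-\lambda_V)\sum_{i<n}\lambda_V^i\sigma$, and we may take $2^n=m_\sigma$ slow. If $x=(1-\lambda_V)v$ is sparse, then $v=\sum_{i\ge0}\lambda_V^ix$ coefficientwise. The distances from $V$ decrease geometrically in $i$, so $v$ is sparse. Thus the mapping cones of $1-\lambda_V$ on the two complexes are quasi-isomorphic. Both complexes have trivial $H_2$, and the last assertion follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{summation}]
We regard $\Sum$ as taking values in $A_k$. By Lemmas \ref{elementary} and \ref{inject}, it suffices to define it on $H_k(\hC_*)$, compatibly with finite cycles, in such a way that
\begin{equation}\label{invariance}
\Sum\Bigl(\sum_e(\phi_e-1)v_e\Bigr)=0
\end{equation}
for all rapid families $(\phi_e)$ of elementary maps and all cycles $(v_e)\in\hC_k(J')$. We may treat one kind of map at a time.

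Let $k=2$. Choose a contraction $\mathsf h$ for each $v_e$, and use its conjugate for $\phi_ev_e$. Enumerate the indices $e$ so that both $\phi_e$ and $v_e$ decrease faster than any power of $e$. Place the cycles coming from $v_e$ in the $e$-th column, all at different heights, or in the $e$-th row, according to the kind of $\phi_e$. Then \eqref{invariance} holds by the definition of $A_k$.

Let $k=3$ and let $V$ be the $x$-axis. By Lemma \ref{sparse}, $\Sum$ is defined on $H_3(\hC^V_*)$. The argument just given applies whenever the maps $\phi_e$ preserve sparseness. This covers maps of the first kind. It also covers $\lambda_V$, which agrees with an elementary map on any compact set. So by Lemma \ref{sparse}, $\Sum$ extends to a $\lambda_V$-invariant map on $H_3(\hC_*)$. Any cycle $(v_e)$ is homologous to $(v'_e+(1-\lambda_V)v''_e)$, with $v'$ a sparse cycle and $v''$ a cycle. Maps of the first kind commute with $\lambda_V$, so \eqref{invariance} holds for them in general.

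In particular $\Sum$ is invariant under $(x/2,y)$, and hence under the homothety $\lambda_0$. Now let $L\in GL^+_2(\R)$. It commutes with $\lambda_0$, so to prove invariance under $L$ it suffices, by Lemma \ref{sparse}, to consider cycles and contractions that are sparse for the origin. On a compact set, $L$ is a product of linear elementary maps. These preserve sparseness for the origin, and the argument above applies once more.

Finally, for $L(x,y)=(x,y+x)$ and $\phi(x,y)=(x+b(x),y)$ we have
\[\phi^{-1}\circ L\circ\phi\circ L^{-1}(x,y)=(x,y+b(x)).\]
This gives \eqref{invariance} for the second kind, after writing the finitely many maps with large $b$ as powers. Conjugation by a quarter turn gives the other two kinds.
\end{proof}

\section{Proofs of main results}
We first combine the two preceding sections.
\begin{prop}\label{key}
We have $H_2(G)=0$, and $u_1c_2$ and $u_1c_1^2$ induce an injection $H_3(G)\to\R^2$.
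\end{prop}
\begin{proof}
We treat $k=2$ first and then $k=3$. The topological group $G$ is contractible \cite{Sma}. So $H_k(G)$ is the homology of $B\overline G$, the homotopy fibre of $BG^\delta\to BG$, and it is computed by smooth simplices in $G$ modulo left translation. After subdivision and a linear homotopy, any class is represented by a cycle $z$ of affine simplices close to the identity. We identify it with the bar cycle given by its vertices. For $k=3$, its secondary numbers are the values on $I(z)$ of the cocycles of Lemma \ref{Lie} (see \cite{Bot}). By that lemma, it is enough to show that $I(z)=\partial\eta$ implies $[z]=0$.

Let $z_j$ be the $j$-th barycentric subdivision of $z$, and let $b_j$ be the subdivision homotopy, so that $\partial b_j=z_{j+1}-z_j$. Both sequences lie in $\cC_*$. We have $I(z_j)=I(z)$. We also have $I(b_j)=0$, since the simplices of $b_j$ lie in $k$-dimensional affine subspaces. By Proposition \ref{vanEst} there is $x\in\cC_{k+1}$ such that $y_j=z_j-\partial x_j$ is thin and $I(x)-\eta$ is a boundary in $\overline{\Lambda}_*$.

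The sequence $x_{j+1}-x_j-b_j$ is a cycle of $\overline{\cC}_*$ whose image under $I$ is a boundary. By Proposition \ref{vanEst} again, it is a boundary plus a thin chain $t$. Thus
\[y_j-y_{j+1}=\partial t_j,\qquad[y_0]=[z]\in H_k(G).\]
The map $\pi$ commutes with the shift of $j$. So Lemma \ref{thin} lifts $[y]$ to a cycle $\tilde y\in\cE_k$ with $\tilde y_j-\tilde y_{j+1}=\partial\tilde t_j$ for some $\tilde t\in\cE_{k+1}$. By the same lemma, $\tilde y_0$ differs by a finite boundary from $z$, placed in bidegree $(0,k)$.

Summing over $j$, we find that $z$ is a total boundary in the double complex of sums $\sum_\tau\tau\otimes v_\tau$, where $\tau$ runs over a countable bounded set $J$ of $p$-simplices and $(v_\tau)\in\hC_q(J)$. By Lemma \ref{fill} this double complex is exact in the $q$-direction for $q<k$. For $k=3$ this uses the case $k=2$. Subtracting total boundaries, we may therefore assume that $z$ bounds an element with components only in bidegrees $(0,k+1)$ and $(1,k)$. This means that
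\[z=\partial u+\sum_a(g_a-1)v_a\]
with $(g_a)$ bounded and $(v_a)$ a cycle. Proposition \ref{summation} gives $[z]=0$.
\end{proof}

The remaining arguments use the Mather--Thurston theorem (\cite{Thu}, \cite{Mat2}). For a surface $\Sigma$, it says that the homotopy fibre $B\overline{Diff_c(\Sigma)}$ has the homology of the space of compactly supported sections of the bundle with fibre $B\overline{\Gamma}_2$ associated to the tangent bundle, naturally under inclusions. For the plane this gives a homology equivalence $BG^\delta\to\Omega^2B\overline{\Gamma}_2$.

\begin{proof}[Proof of Corollary \ref{HT}]
Since $B\overline{\Gamma}_2$ is $3$-connected \cite{Thu}, Proposition \ref{key} and the Hurewicz theorem show that it is $4$-connected and that
\[H_3(G)\cong\pi_5(B\overline{\Gamma}_2)\cong H_5(B\overline{\Gamma}_2).\]
The Serre spectral sequence then gives an exact sequence
\[H_6(BS\Gamma_2)\to H_6(BSO(2))\to H_5(B\overline{\Gamma}_2)\to H_5(BS\Gamma_2)\to0.\]
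The two secondary classes map $H_5(BS\Gamma_2)$ onto $\R^2$ by \cite{Ras}, and they are injective on $H_5(B\overline{\Gamma}_2)$ by Proposition \ref{key}. Hence they identify both groups, and $H_3(G)$, with $\R^2$. The first map is therefore onto, so the cube of the Euler class takes the value $1$ on an integral cycle.
\end{proof}

\begin{proof}[Proof of Corollary \ref{surfaces}]
By Corollary \ref{HT} and obstruction theory, the space of sections is $2$-connected. Its third homotopy group is $H^2(\Sigma,\partial\Sigma;\pi_5(B\overline{\Gamma}_2))\cong\R^2$, and it comes from any disc. The secondary classes are defined on $H_3(Diff^\delta_c(\Sigma))$, and they restrict to an isomorphism $H_3(B\overline{Diff_c(\Sigma)})\cong\R^2$. So this group injects into $H_3(Diff^\delta_c(\Sigma))$, and the transgression from $H_4(BDiff_c(\Sigma))$ vanishes. The assertions on homology follow from the Serre spectral sequence. Dually, $H^4(BDiff_c(\Sigma),\Q)$ injects into $H^4(Diff^\delta_c(\Sigma),\Q)$, which gives the statement on $e_2$.
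\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The homology of $G\cong Diff_c(D^2)$ was found in Proposition \ref{key} and the proof of Corollary \ref{HT}. We have $Diff_+(S^2)\simeq SO(3)$ by \cite{Sma}, and the homology of $BSO(3)$ in degrees $1,2,3,4$ is $0,\Z/2,0,\Z$. Corollary \ref{surfaces} thus gives
\[H_1(Diff^\delta_+(S^2))=0,\qquad H_2(Diff^\delta_+(S^2))=\Z/2,\qquad H_3(Diff^\delta_+(S^2))\cong\R^2,\]
the last isomorphism being given by the secondary classes. So \eqref{incl} is an integral isomorphism for $k=0,1,3$. For $k=2$ it is the map $0\to\Z/2$, whose cokernel is detected by the Stiefel--Whitney class $w_2$. In this one degree the isomorphism in Theorem \ref{main} therefore holds only after inverting $2$; in particular it holds with the rational coefficients of \cite{Bow}.

Finally, $H_4(Diff^\delta_+(S^2))$ maps onto $H_4(BSO(3))=\Z$. The image of \eqref{incl} maps to zero there, because $BDiff_c(D^2)$ is contractible. Hence \eqref{incl} is not rationally surjective for $k=4$.
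\end{proof}

\end{document}
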